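\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fail}{\mathrm{fail}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{List Decoding Capacity from Erasure Codes,\\ with Optimally Sparse Parity Checks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

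\begin{abstract}
We show that list decoding over large alphabets is governed by the erasure channel. Take \emph{any} family of binary linear codes with linear distance that corrects a $\rho$ fraction of \emph{random erasures}, and group its coordinates at random into symbols of constant size. The result is list decodable from \emph{worst-case errors} up to radius $\rho-\eps$, with list size $O(1/\eps)$.

We make this explicit through a variant of the Alon--Edmonds--Luby construction that has no high-rate outer code. For every $R\in(0,1)$, small $\eps>0$ and $k\in\mathbb{N}$, we obtain explicit codes of rate $R$ with the following properties.
\begin{itemize}
\item They meet the $\eps$-relaxed average-radius generalized Singleton bound for all sets of at most $k$ codewords, over an alphabet of size $2^{\poly(k/\eps)}$.
\item Their parity checks have weight $(1+o(1))\log(1/\eps)/\log(1/R)$ as $\eps\to0$, for every $k$.
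\item They are list decodable from radius $1-R-\eps$ in deterministic polynomial time, with lists of size at most $5/\eps$.
\end{itemize}
The check weight is optimal, including the leading constant. The capacity-achieving LDPC codes of Jeronimo, Mittal, Srivastava and Tulsiani have checks of weight $2^{\poly(1/\eps)}$, and codes that are linear over their own alphabet, such as random Gallager codes, need weight $\Omega(1/\eps)$.
\end{abstract}

\section{Introduction}

A code is a set $\cC\subseteq\Sigma^n$, and its rate is $R=\frac1n\log_{|\Sigma|}|\cC|$. We write $\Delta(g,h)$ for the fraction of positions in which two words differ. A code of rate $R$ cannot recover from the loss of more than a $1-R$ fraction of its symbols, even if the lost positions are random and are known to the receiver. This paper compares that mild kind of noise with a much harsher one, in which an adversary chooses the positions, hides them, and fills them with wrong values.

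\paragraph{List decoding capacity.}
Against such an adversary, the decoder may return a short list containing the transmitted word. Guruswami and Rudra~\cite{GR08} gave the first explicit codes for which this is possible at radius $1-R-\eps$. Shangguan and Tamo~\cite{ST20} showed that lists of size $\Omega(1/\eps)$ are then unavoidable. The matching guarantee, the (relaxed, average-radius) \emph{generalized Singleton bound}, asks that
\begin{equation}\label{eq:gsb}
\E_{h\in\cH}\Delta(g,h)\ \ge\ \frac{|\cH|-1}{|\cH|}\,(1-R-\eps)
\end{equation}
for every word $g$ and every small set $\cH$ of codewords. Chen and Zhang~\cite{CZ25} proved it for folded Reed--Solomon codes, using only that these are \emph{subspace designs}~\cite{GX13,GK16}. Capacity has since been reached algorithmically with Reed--Solomon codes~\cite{BCP26,Jer26}, and with one-point algebraic geometry codes over constant alphabets~\cite{XYZ26}.

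\paragraph{Expander-based codes.}
Jeronimo, Mittal, Srivastava and Tulsiani~\cite{JMST25} obtained \eqref{eq:gsb} over constant alphabets from the construction of Alon, Edmonds and Luby (AEL)~\cite{AEL95}. It combines an expander, a short inner code that is already list decodable to capacity, and an outer code of rate close to $1$. Later work gave near-linear time decoders~\cite{ST25,JSi25}, and transferred general local properties~\cite{JSh25} and the subspace design property~\cite{GGH26} from the inner code.

\paragraph{Sparse parity checks.}
The codes of~\cite{JMST25} were the first explicit low-density parity-check (LDPC) codes to reach list decoding capacity. Random ones were known from~\cite{MRRSW20}; see also~\cite{Sil26}. The basic quantitative question about LDPC codes, going back to Gallager~\cite{Gal63}, is how sparse the checks can be at gap $\eps$ from capacity. For random noise the answer is $\Theta(\log(1/\eps))$~\cite{Gal63,LMSS01,SU03}. For list decoding, the bound in~\cite{JMST25} is $2^{\poly(1/\eps)}$. We know of no earlier construction, even a random one, with checks of weight $o(1/\eps)$.

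\subsection{Folded erasure codes and our results}

We determine the optimal sparsity, and attain it explicitly. As in~\cite{JMST25}, the alphabet is a vector space, and linearity and parity checks refer to the base field.

\begin{theorem}[Corollaries~\ref{cor:main} and~\ref{cor:algo}]\label{thm:intro}
Fix $R\in(0,1)$ and $\kappa>0$. For every sufficiently small $\eps>0$ and every $k\in\mathbb{N}$, there is an explicit infinite family of $\F_2$-linear codes $\cC\subseteq(\F_2^b)^n$ of rate at least $R$ such that:
\begin{enumerate}
\item Inequality \eqref{eq:gsb} holds for all $g$ and all nonempty $\cH\subseteq\cC$ with $|\cH|\le k$.
\item $\cC$ is the kernel of a binary matrix with at most $(1+\kappa)\frac{\log(1/\eps)}{\log(1/R)}$ ones in each row and column.
\item The symbol length satisfies $b\le k^4(1/\eps)^{O_R(1)}$.
\item Every ball of radius $1-R-\eps$ contains at most $5/\eps$ codewords, and these can be found deterministically in time $O_{R,\eps,k}(1)\cdot n^{O(1)}$.
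\end{enumerate}
\end{theorem}

No smaller leading constant is possible in item~2, even with subexponential lists and an arbitrarily large alphabet (Proposition~\ref{prop:lower}). So worst-case list decoding needs, to first order, exactly the check weight that random erasures need. The same proposition shows that codes which are linear over their own alphabet need weight at least $R/(2\eps)$. Our codes are therefore exponentially sparser than any capacity-achieving Gallager code over a large field.

\paragraph{Erasure thresholds are list decoding radii.}
The agreement with the erasure bound comes from a general principle. For a linear code $C\subseteq\F_2^N$ and $E\subseteq[N]$, let $C(E)$ be the subcode supported in $E$. Call $E$ \emph{$\rho$-random} if it contains each coordinate independently with probability $\rho$. The \emph{erasure threshold} of a family of codes is the supremum of all $\rho$ for which $\E\dim C(E)=o(N)$. A \emph{random $s$-folding} of $C$ partitions the coordinates uniformly at random into groups of size $s$, and treats each group as one symbol. (If $s\nmid N$, first append fewer than $s$ zeros.)

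\begin{theorem}[Informal version of Corollary~\ref{cor:threshold}]\label{thm:intro-fold}
Consider any family of binary linear codes with relative distance at least $\delta>0$ and erasure threshold $\rho^*$. For some $s=\poly(k/(\delta\eps))$, a random $s$-folding satisfies, with high probability,
\[
\sum_{h\in\cH}\Delta(g,h)\ \ge\ (|\cH|-1)(\rho^*-\eps)\qquad\text{for all $g$ and all sets $\cH$ of at most $k$ codewords.}
\]
At any radius above $\rho^*$, random foldings have exponentially large lists.
\end{theorem}

Folding changes neither the rate nor the parity checks, encoder or algebraic structure of a code. Thus any structural property that is compatible with linear distance and erasure capacity is compatible with list decoding capacity. Random folding was studied by Rudra and Wootters~\cite{RW15}, who obtained near-optimal rates in the high-noise regime. Theorem~\ref{thm:intro-fold} gives the exact radius at every rate. It also complements the result of~\cite{PSW25} that list decoding capacity implies capacity on a random channel.

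\paragraph{Remarks.}
\begin{itemize}
\item[-] We prove the subspace design property in both theorems. The consequences of that property for list recovery and other local properties~\cite{BCDZ25,GGH26} therefore apply as well.
\item[-] The alphabet in Theorem~\ref{thm:intro} is singly exponential in $\poly(k/\eps)$. At list size $O(1/\eps)$, the alphabets in~\cite{JMST25,GGH26} are doubly exponential. We have not optimized the polynomial.
\item[-] ``Explicit'' means that the parity-check matrix is computed deterministically in time $O_{R,\eps,k}(1)\cdot n^{O(1)}$. The constant is very large, since the inner code is found by exhaustive search.
\item[-] We do not resolve the central open problem of the area, which is explicit capacity over a fixed alphabet such as $\{0,1\}$ (see~\cite{KR26}). Our arguments need symbols that grow with $1/\eps$.
\end{itemize}

\subsection{An overview of proofs and techniques}

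\paragraph{Types.}
Let $A$ be a low-dimensional space of codewords. Each bit of the code is a linear functional on $A$, so the bits of a symbol $v$ span a subspace $X_v\subseteq A^*$, which we call its \emph{type}. If $A$ is a minimal counterexample to the subspace design property, then $\E_v\dim(X_v\cap W)<\rho\dim W$ for every nonzero $W\subseteq A^*$. Arguments with such profiles of subspaces appear in~\cite{BCDZ25,JSh25,GGH26}.

\paragraph{Erasures are the worst case.}
After a random folding, the bits receive almost independent types. We replace these types, one bit at a time, by the all-or-nothing type that equals $A^*$ with probability $\rho$ and $0$ otherwise. The inequality above says precisely that no replacement decreases the expected dimension of the space of solutions. At the end we are looking at the erasure channel, where there are almost surely no solutions. Hybrid comparisons with the erasure channel are familiar in information theory~\cite{PW17,Sam16}; see also~\cite{Bha26}. Here we apply one to subspaces.

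\paragraph{A tree of syndromes.}
An AEL analysis shows that $A$ vanishes on most inner blocks, and an outer code must remove the rest. An outer code of rate $1-\eps$ has to cover every bit using only $\eps$ checks per bit, so some check has weight $1/\eps$. We use instead an outer code with \emph{many} checks of constant weight, and avoid paying for them. The code has several layers, arranged in a binary tree. The outer syndromes of two sibling layers are not set to zero. They become the right-hand sides of the inner checks of their parent. Only the root pays for its outer checks, and the root is an $O(\eps)$ fraction of the code.

The analysis makes two passes. Going up the tree, every layer is seen to be sparse. Going down, every layer is seen to be zero. This is reminiscent of the cascades of Spielman~\cite{Spi96} and of Luby et al.~\cite{LMSS01}, and of spatial coupling~\cite{KRU11}.

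\paragraph{Sampling many types.}
If $\dim A=r$, there are up to $2^{r^2}$ types. Sampling them with a spectral expander takes degree exponential in $r^2$. We do use an expander of that degree, but we split each of its right vertices into many symbols, one for each $D$-tuple of its edges. A type has only $r^2$ bits of entropy, so it says little about a typical entry of the tuple once $D\gg r^2$. The splitting is in the spirit of the zig-zag product~\cite{RVW02}, and the entropy step is the one used in parallel repetition~\cite{Raz98}.

\paragraph{Outline of our algorithm.}
The decoder makes the same two passes. In each layer it computes all local lists, and chooses among their entries by enumerating vectors in a few eigenspaces of constant dimension, as in~\cite{BRS11}. The regularity-based decoders of~\cite{ST25,JSi25} are closely related. The remaining errors are sparse, and are removed from the root downwards.

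\section{Preliminaries}

\subsection{Codes and subspace designs}

Logarithms are to base $2$. Unless stated otherwise, a code is an $\F_2$-linear subspace $\cC\subseteq(\F_2^b)^n$. It has \emph{check weight} $w$ if it is the kernel of a binary matrix with at most $w$ ones in each row and column. We write $\pi_v$ for the projection to the symbol at position $v$.

\begin{definition}[Subspace design]
A code $\cC$ is an \emph{$(r,\rho)$-design} if every subspace $A\subseteq\cC$ of dimension at most $r$ satisfies $\E_v\dim\pi_v(A)\ge\rho\dim A$.
\end{definition}

Taking $\dim A=1$ shows that a design has relative distance at least $\rho$. We include a proof of the next lemma for completeness.

\begin{lemma}[\cite{CZ25}]\label{lem:cz}
Let $\cC$ be an $(r,\rho)$-design. For every word $g$ and every $\cH\subseteq\cC$ with $1\le|\cH|\le r+1$, we have $\sum_{h\in\cH}\Delta(g,h)\ge(|\cH|-1)\rho$. If $r\ge1/\eta$, then every ball of radius $\rho-\eta$ contains at most $1/\eta$ codewords.
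\end{lemma}

\begin{proof}
Let $I_v$ be the set of codewords that agree with $g$ at $v$, and put $f(\cH)=\E_v(|I_v\cap\cH|-1)_+$. We show $f(\cH)\le(1-\rho)(|\cH|-1)$ by induction on $|\cH|$. Singletons are trivial.

Otherwise, choose an affine basis $h_0,\dots,h_a\in\cH$ of the affine span of $\cH$, so that $1\le a\le r$. Let $A$ be the span of the differences $h_j-h_0$. Let $\cH_j$ consist of the members of $\cH$ that lie in the affine span of $h_0,\dots,h_j$ but not in that of $h_0,\dots,h_{j-1}$. These $a+1$ nonempty sets partition $\cH$, and words from distinct parts are affinely independent. So if $I_v$ meets $p_v$ parts, then $p_v-1\le\dim(A\cap\ker\pi_v)$. Hence
\[
f(\cH)=\sum_jf(\cH_j)+\E_v(p_v-1)_+\le(1-\rho)\sum_j(|\cH_j|-1)+(1-\rho)a=(1-\rho)(|\cH|-1).
\]
The first assertion follows because $\sum_{h\in\cH}(1-\Delta(g,h))\le1+f(\cH)$. If a ball of radius $\rho-\eta$ contained $k=\lfloor1/\eta\rfloor+1$ codewords, we would get $k(\rho-\eta)\ge(k-1)\rho$. This says $k\eta\le\rho\le1$, which is false.
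\end{proof}

For a subspace $A\subseteq\cC$, the \emph{type} $X_v\subseteq A^*$ is the span of the $b$ functionals on $A$ given by the bits at position $v$. Thus $\dim X_v=\dim\pi_v(A)$. A space of dimension at most $r$ has at most $2^{r^2}$ subspaces.

\begin{lemma}[Minimal counterexamples]\label{lem:minimal}
If $\cC$ is not an $(r,\rho)$-design, then it has a nonzero subspace $A$ of dimension at most $r$ whose types satisfy
\[
\E_v\dim(X_v\cap W)<\rho\dim W\qquad\text{for every nonzero subspace }W\subseteq A^*.
\]
\end{lemma}

\begin{proof}
Take $A$ of least dimension with $\E_v\dim\pi_v(A)<\rho\dim A$. Given $W\neq0$, let $A'\subsetneq A$ be its annihilator. Then $\dim\pi_v(A')=\dim X_v-\dim(X_v\cap W)$, and $\E_v\dim\pi_v(A')\ge\rho(\dim A-\dim W)$ by minimality. Subtract.
\end{proof}

\subsection{Expanders}

Norms of functions on finite sets are $L^2$ norms for the uniform probability measure. A biregular bipartite multigraph has \emph{expansion $\lambda$} if averaging over neighbors, in either direction, multiplies the norm of a mean-zero function by at most $\lambda$. For functions $\Phi,\Psi$ from its two sides to a Euclidean space, and a random edge $(u,v)$, we then have
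\begin{equation}\label{eq:mixing}
\E\ip{\Phi(u)}{\Psi(v)}\le\ip{\E\Phi}{\E\Psi}+\lambda\|\Phi\|\|\Psi\|.
\end{equation}

\begin{fact}[\cite{LPS88}]\label{fact:lps}
For every $\lambda>0$ there are arbitrarily large $d$ for which there is an explicit infinite family of $d$-regular bipartite graphs with expansion $\lambda$.
\end{fact}

\begin{fact}[Expander codes, \cite{SS96}]\label{fact:ss}
For every $K\in\mathbb{N}$ there are $w_0,\delta_0>0$ with the following property. For all large $n_0$, one can construct in polynomial time a binary matrix $B$ with $n_0$ columns, at most $n_0/(2K)$ rows, and at most $w_0$ ones per row and column, such that any $y$ of weight at most $\delta_0n_0$ can be computed from $By$ in polynomial time. In particular, $By=0$ forces such a $y$ to be zero.
\end{fact}

The lengths in~\cite{SS96} have bounded consecutive ratios, so every large $n_0$ is reached by deleting columns from a slightly longer code of higher rate.

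\section{A local-to-global theorem with sparse checks}\label{sec:global}

Fix integers $K,r,s\ge1$ and a real $\eta\in(0,1/2)$. Take $w_0,\delta_0$ from Fact~\ref{fact:ss}, and set
\begin{equation}\label{eq:params}
\begin{gathered}
h=\lceil\log(1/\eta)\rceil,\qquad M=2^{h+1}-1,\qquad\Lambda=2Kw_0+1,\qquad\beta=\delta_0\Lambda^{-h},\\
D=\lceil2^{16}r^2\beta^{-2}\eta^{-6}\rceil,\qquad\lambda=2^{-r^2}D^{-1/2}.
\end{gathered}
\end{equation}
Note that $1/\eta\le M\le4/\eta$ and $1/\beta=(1/\eta)^{O_K(1)}$.

\paragraph{The graph.}
Let $G_0$ be a $d$-regular bipartite graph with expansion $\lambda$, whose sides $U$ and $Z$ have size $n_0$. Write $\Gamma(z,i)\in U$ for the $i$-th neighbor of $z\in Z$. We define a multigraph $G$ between $U$ and $V=Z\times[d]^D$. The vertex $v=(z,i_1,\dots,i_D)$ has $D$ edges, and the $j$-th goes to $\Gamma(z,i_j)$. Every $u\in U$ then has degree $Dd^D$. We write $v(e)$ for the endpoint of an edge $e$ in $V$, and $e\sim u$ for a uniformly random edge at $u$.

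\begin{lemma}\label{lem:graph}
The graph $G$ has expansion $\sqrt{2/D}$. Moreover, let $X$ be any function from $V$ to a set of size at most $2^{r^2}$. Let $\mu$ be the law of $X(v)$ for uniform $v$, and let $\mu_u$ be the law of $X(v(e))$ for $e\sim u$. Then
\[
\E_u\|\mu_u-\mu\|_{\TV}\le2r/\sqrt D.
\]
\end{lemma}

\begin{proof}
Given $z$, the $D$ neighbors of a random $v=(z,i_1,\dots,i_D)$ are independent. So for a mean-zero function $f$ on $U$, the average of $f$ over these neighbors has second moment at most $(1/D+\lambda^2)\|f\|^2\le(2/D)\|f\|^2$.

For the second part, let $\mu^z$ be the law of $X(v)$ given $z$, and let $\mu^{z,j,i}$ be its law given $z$ and $i_j=i$. Fix $z$. Since $i_1,\dots,i_D$ are independent, the mutual informations $I(X(v);i_j)$ sum to at most the entropy of $X(v)$, which is at most $r^2$ bits. The inequalities of Pinsker and Jensen give
\[
\E_{j,i}\|\mu^{z,j,i}-\mu^z\|_{\TV}\le r/\sqrt D.
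\]
Now $\mu_u$ is the average of $\mu^{z,j,i}$ over all $j$ and all $(z,i)$ with $\Gamma(z,i)=u$. Let $\nu_u$ be the corresponding average of $\mu^z$. By convexity, $\E_u\|\mu_u-\nu_u\|_{\TV}\le r/\sqrt D$.

Finally, view these laws as vectors, with Euclidean norm $|\cdot|$. Expansion of $G_0$ gives $\E_u|\nu_u-\mu|^2\le\lambda^2\E_z|\mu^z-\mu|^2\le\lambda^2$. By Cauchy--Schwarz, $\E_u\|\nu_u-\mu\|_{\TV}\le2^{r^2/2}\lambda\le r/\sqrt D$.
\end{proof}

\paragraph{The code.}
Put $N_0=sDd^D$, and let $H\in\F_2^{m\times N_0}$ with $N_0/K\le m\le N_0$. We regard $\ker H$ as a code with $Dd^D$ symbols of $s$ bits each, and call it the \emph{inner code}. Let $B$ be the matrix of Fact~\ref{fact:ss}, with its columns indexed by $U$.

A \emph{layer} $x$ puts $s$ bits on each edge of $G$. After ordering the edges at each vertex, we may write $x=(x_u)_{u\in U}$ with $x_u\in\F_2^{N_0}$. Let $Bx$ be the tuple of vectors $\sum_uB_{ju}x_u\in\F_2^{N_0}$, one for each row $j$ of $B$.

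A word consists of one layer $x^t$ for each of the $M$ nodes $t$ of a complete binary tree of height $h$. Its symbol at $v\in V$ lists the contents of the $D$ edges at $v$ in all layers. So the block length is $n=n_0d^D$ and the symbol length is $b=MDs$.

Suppose $t$ has children $t'$ and $t''$. Cut each vector in $Bx^{t'}$ and $Bx^{t''}$ into $K$ pieces of $m$ bits, padding with zeros. There are at most $n_0$ pieces, and we assign them to distinct vertices of $U$ in a fixed way. Let $\sigma^t_u(x)\in\F_2^m$ be the piece assigned to $u$. It is zero if $u$ receives no piece or if $t$ is a leaf.

\begin{definition}
The code $\cC$ consists of all words $x$ such that
\[
Hx^t_u=\sigma^t_u(x)\quad\text{for all $t$ and $u$,}\qquad\text{and}\qquad Bx^{\mathrm{root}}=0.
\]
\end{definition}

We will use two properties of the map $\sigma$.
\begin{itemize}
\item[(P1)] Changing the two child layers of $t$ at a total of $p$ vertices changes $\sigma^t_u$ for at most $Kw_0p$ vertices $u$.
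\item[(P2)] The tuple $(\sigma^t_u)_{u\in U}$ determines $Bx^{t'}$ and $Bx^{t''}$. If it is zero, so are they.
\end{itemize}

\begin{theorem}\label{thm:global}
Suppose that $H$ has at most $w$ ones per row and column, and that the inner code is an $(r,\rho)$-design. Then $\cC$ has check weight $w+w_0$, has rate at least $1-m/N_0-\eta$, and is an $(r,\rho-\eta)$-design.
\end{theorem}

The first two assertions are immediate. Each check is a row of $H$, a row of $B$, or the sum of one of each, and each bit occurs in at most $w+w_0$ checks. There are $Mn_0N_0$ bits and at most $Mn_0m+n_0N_0/(2K)\le(M+1)n_0m$ checks, and $1/M\le\eta$.

For the third, suppose that $\cC$ is not an $(r,\rho-\eta)$-design. Let $A$ and its types $X_v$ be given by Lemma~\ref{lem:minimal}. Apply Lemma~\ref{lem:graph} to the function $v\mapsto X_v$, and call $u$ \emph{typical} if $\|\mu_u-\mu\|_{\TV}\le\eta$. Since $2r/\sqrt D\le\beta\eta$, all but $\beta n_0$ vertices are typical.

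\begin{claim}\label{claim:local}
If $u$ is typical and $\sigma^t_u(x)=0$ for all $x\in A$, then $x^t_u=0$ for all $x\in A$.
\end{claim}

\begin{proof}
The space $A'=\{x^t_u:x\in A\}$ lies in the inner code. Let $W\subseteq A^*$ be spanned by the functionals given by the bits of $x^t_u$, so that $\dim W=\dim A'\le r$. Suppose $W\ne0$. The functionals on an edge $e$ at $u$, in layer $t$, lie in both $W$ and $X_{v(e)}$. The design property of the inner code therefore gives
\[
\rho\dim W\le\E_{e\sim u}\dim\pi_e(A')\le\E_{e\sim u}\dim(X_{v(e)}\cap W).
\]
The function $X\mapsto\dim(X\cap W)$ takes values in $[0,\dim W]$. As $u$ is typical, the right side is at most $\E_v\dim(X_v\cap W)+\eta\dim W<\rho\dim W$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $S_t$ be the set of $u$ for which $x^t_u\ne0$ for some $x\in A$. By Claim~\ref{claim:local}, a leaf has $|S_t|\le\beta n_0$. By the claim and (P1), any other node has
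\[
|S_t|\le\beta n_0+Kw_0(|S_{t'}|+|S_{t''}|).
\]
By induction, a node at height $j$ has $|S_t|\le\Lambda^j\beta n_0\le\delta_0n_0$.

Now fix $x\in A$. If $Bx^t=0$, then applying Fact~\ref{fact:ss} to each of the $N_0$ bit positions gives $x^t=0$. In that case $\sigma^t_u(x)=Hx^t_u=0$ for all $u$, so $Bx^{t'}=Bx^{t''}=0$ by (P2). Starting at the root, we conclude that $x=0$. This contradicts $A\neq0$.
\end{proof}

We now instantiate the theorem with the inner codes of Section~\ref{sec:inner}.

\begin{corollary}\label{cor:main}
Fix $R\in(0,1)$ and $\kappa>0$. Let $\eps$ be sufficiently small, let $k\in\mathbb{N}$, and put $\eta=\eps/5$ and $r=\max\{k,\lceil1/\eta\rceil\}$. There is an explicit infinite family of $(r,1-R-4\eta)$-designs of rate at least $R$ that satisfy items 1--3 of Theorem~\ref{thm:intro}.
\end{corollary}

\begin{proof}
Choose $R'\in(R,1)$ with $\log(1/R)\le(1+\kappa/2)\log(1/R')$, and let $w=\lceil\log(1/\eta)/\log(1/R')\rceil$. Let $K=\lceil2/(1-R)\rceil$, so that $w_0$ and $\delta_0$ depend only on $R$. Let $s$ be the least multiple of $w$ with $\eta^2s\ge2r^2+\log s+3$. Then $s=O(r^2/\eta^2)$.

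Use the parameters \eqref{eq:params}, and take $d$ large in Fact~\ref{fact:lps}. By Lemma~\ref{lem:gallager} and Theorem~\ref{thm:folding} with $c=\eta^2$, there is a matrix $H$ with $m=\lfloor(1-R-\eta)N_0\rfloor\ge N_0/K$ rows and at most $w$ ones per row and column, whose kernel is an $(r,1-R-3\eta)$-design. Its size does not depend on $n_0$, so we can find it by exhaustive search.

Theorem~\ref{thm:global} now gives the rate and the design property, and Lemma~\ref{lem:cz} gives item~1. For small $\eps$, the check weight $w+w_0$ satisfies item~2. Finally, $b=MDs\le k^4(1/\eps)^{O_R(1)}$.
\end{proof}

\paragraph{The check weight cannot be reduced.}
The first part of the next proposition is the standard counting argument for the erasure channel; compare~\cite{SU03}.

\begin{proposition}\label{prop:lower}
Fix $R\in(0,1)$, $0<\eps<1-R$ and $w\in\mathbb{N}$. Consider an infinite family of codes in $\Sigma^n$ of rate at least $R$, defined by linear checks that each read at most $w$ symbols. Suppose all balls of radius $1-R-\eps$ contain $|\Sigma|^{o(n)}$ codewords.
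\begin{enumerate}
\item If $\Sigma=\F_2^b$ and the checks are $\F_2$-linear, then $w\ge\log((1-R)/\eps)/\log(1/R)$.
\item If $\Sigma=\F_q$ and the checks are $\F_q$-linear, then $w\ge R/(2\eps)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that the checks are linearly independent. All codewords supported in a set $E$ of $\lfloor(1-R-\eps)n\rfloor$ positions lie in the ball around zero.

For (1), there are at most $(1-R)bn$ checks. Each misses a uniformly random $E$ with probability at least $R^w-o(1)$. So for some $E$, the subcode supported in $E$ has dimension at least
\[
b|E|-(1-R)(1-R^w+o(1))bn=\big((1-R)R^w-\eps-o(1)\big)bn.
\]
Hence $(1-R)R^w\le\eps$.

For (2), suppose $2\eps w<R$. Select $\lceil2\eps n\rceil$ checks, or all of them if there are fewer. For large $n$ they read at most $Rn$ positions, so some $E$ avoids them. Then at most $\max\{(1-R-2\eps)n,0\}$ checks meet $E$. Thus $E$ supports a subcode of dimension $\Omega(n)$, a contradiction.
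\end{proof}

\section{Inner codes from erasure codes}\label{sec:inner}

For a linear code $C\subseteq\F_2^N$, let $\fail_C(\rho)$ be the probability that $C(E)\ne0$ for a $\rho$-random set $E$. For a vector space $Y$, let $C\otimes Y$ be the space of all $x\in Y^N$ that satisfy the parity checks of $C$.

\paragraph{Comparison with the erasure channel.}
The following lemma holds for every linear code.

\begin{lemma}\label{lem:compare}
Let $X_1,\dots,X_N$ be independent random subspaces of a finite-dimensional space $Y$. Suppose that $\E\dim(X_i\cap W)\le\rho\dim W$ for all $i$ and all subspaces $W\subseteq Y$. Then, for $\rho$-random $E$,
\[
\E\dim\{x\in C\otimes Y:\ x_i\in X_i\text{ for all }i\}\ \le\ \dim Y\cdot\E\dim C(E).
\]
\end{lemma}

\begin{proof}
Fix $i$ and condition on all $X_j$ with $j\ne i$. Consider the map $x\mapsto x_i$ on the space
\[
\{x\in C\otimes Y:\ x_j\in X_j\text{ for all }j\ne i\}.
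\]
Let $W$ be its image, and let $a$ be the dimension of its kernel. The dimension in the statement equals $a+\dim(X_i\cap W)$, so its conditional expectation is at most $a+\rho\dim W$.

This bound is attained if we replace $X_i$ by an independent subspace that equals $Y$ with probability $\rho$ and $0$ otherwise. So the replacement does not decrease the expectation. Make it for $i=1,\dots,N$ in turn. The final space is $C(E)\otimes Y$, where $E=\{i:X_i=Y\}$ is $\rho$-random.
\end{proof}

\begin{theorem}[Random folding]\label{thm:folding}
Let $C\subseteq\F_2^N$ satisfy $\fail_C(\rho)\le2^{-cN}$. Suppose that $s$ divides $N$ and $cs\ge2r^2+\log s+3$. Then a random $s$-folding of $C$ is an $(r,\rho)$-design with probability at least $1-r^2N2^{-cN/2}$.
\end{theorem}

\begin{proof}
Put $n=N/s$. A folding is a map $\phi:[N]\to[n]$ whose fibers all have size $s$. Suppose it does not give a design. Take $A$ from Lemma~\ref{lem:minimal}, and identify $A^*$ with $\F_2^a$, where $1\le a\le r$. We obtain subspaces $X_1,\dots,X_n\subseteq\F_2^a$ such that:
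\begin{enumerate}
\item[(i)] $\E_v\dim(X_v\cap W)\le\rho\dim W$ for all subspaces $W$;
\item[(ii)] some nonzero $x\in C\otimes\F_2^a$ has $x_i\in X_{\phi(i)}$ for all $i$.
\end{enumerate}
For (ii), let $x_i$ be the $i$-th coordinate functional on $A$.

There are at most $r2^{r^2n}$ choices of $a$ and $X_1,\dots,X_n$. Fix one that satisfies (i). If the values $\phi(i)$ are independent and uniform, then Lemma~\ref{lem:compare} and Markov's inequality bound the probability of (ii) by $r\E\dim C(E)\le rN2^{-cN}$.

A random folding is such a $\phi$ conditioned on having equal fibers. Since $N!\ge(N/e)^N$ and $s!\le e\sqrt s\,(s/e)^s$, this event has probability $N!/(s!^nn^N)\ge(e\sqrt s)^{-n}$. The total failure probability is therefore at most
\[
r^2N\,\big(2^{r^2}e\sqrt s\big)^n\,2^{-cN}\le r^2N2^{-cN/2}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:threshold}
Consider a family of binary linear codes with relative distance at least $\delta>0$ and erasure threshold $\rho^*$.
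\begin{enumerate}
\item For $0<\rho<\rho^*$ and $r\in\mathbb{N}$, there is $s=\poly(r,1/\delta,1/(\rho^*-\rho))$ such that a random $s$-folding is an $(r,\rho)$-design with probability $1-2^{-\Omega(N)}$.
\item For $\rho>\rho^*$ and any fixed $s$, there are infinitely many codes in the family for which a random $s$-folding has, with high probability, $2^{\Omega(N)}$ codewords in a ball of radius $\rho$.
\end{enumerate}
\end{corollary}

\begin{proof}
Changing one coordinate of $E$ changes $\dim C(E)$ by at most one, so McDiarmid's inequality applies to this dimension.

For (1), let $\gamma=(\rho^*-\rho)/2$, and let $E$ be $(\rho+\gamma)$-random. For large $N$ we have $\E\dim C(E)\le\gamma\delta N/8$. So $\dim C(E)\le\gamma\delta N/4$, except with probability $e^{-\gamma^2\delta^2N/32}$.

Put $\theta=\ln(1+\gamma/\rho)\ge\gamma$. Draw a Poisson number, of mean $\theta N$, of independent uniform coordinates, and delete them from $E$. The remaining set is $\rho$-random. While $C(E)\neq0$, each draw lowers its dimension with probability at least $\delta$. A Poisson variable of mean at least $\gamma\delta N$ is below $\gamma\delta N/4$ with probability at most $e^{-\gamma\delta N/4}$. Hence $\fail_C(\rho)\le2e^{-\gamma^2\delta^2N/32}$, and Theorem~\ref{thm:folding} applies.

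For (2), pick $\rho'\in(\rho^*,\rho)$. For infinitely many codes, a $\rho'$-random set supports a subcode of dimension $\Omega(N)$ in expectation, and hence with high probability. The first $\lfloor\rho N/s\rfloor$ groups of a random folding form a uniformly random set of $\rho N-O(s)$ coordinates. This set can be coupled to contain a $\rho'$-random set with high probability. All codewords supported on it lie in the ball of radius $\rho$ around zero.
\end{proof}

\paragraph{Sparse erasure codes.}
It remains to supply the erasure codes used in Corollary~\ref{cor:main}. The following is a first-moment calculation for Gallager's ensemble~\cite{Gal63}. We give it in full because we need both the sharp constant and an exponentially small failure probability.

\begin{lemma}\label{lem:gallager}
Fix $0<R<R'<1$. Let $\eta>0$ be sufficiently small, and put $w=\lceil\log(1/\eta)/\log(1/R')\rceil$. For all large $N$ divisible by $w$, there is a matrix $H\in\F_2^{m\times N}$ with $m=\lfloor(1-R-\eta)N\rfloor$ and at most $w$ ones per row and column, such that $\fail_{\ker H}(1-R-3\eta)\le2^{-\eta^2N}$.
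\end{lemma}

\begin{proof}
Take independent uniformly random partitions of $[N]$ into blocks of size $w$. List the blocks partition by partition, and let the rows of $H$ be the indicators of the first $m$ blocks. At most $w$ partitions are used. As $\eta$ is small, we may assume that $w$ is large, that $m\ge(1-R)N/2$, and that at least eight partitions are used in full.

Fix a word $y$ of weight $t=xN>0$. A random permutation of $y$ is a vector of independent Bernoulli$(x)$ bits, conditioned on an event of probability at least $1/(N+1)$. Therefore
\begin{equation}\label{eq:even}
\Pr[Hy=0]\le(N+1)^w\Big(\frac{1+|1-2x|^w}{2}\Big)^m.
\end{equation}

\emph{Distance.} Fix $\delta\in(0,1/4)$ such that $\delta\ln(e/\delta)\le(1-R)/12$. There are at most $(e/x)^t$ words of weight $t$.

Suppose first that $x\le w^{-3}$. If $y$ satisfies all checks of one partition, then $t$ is even and the support of $y$ lies in some $t/2$ blocks. This has probability at most
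\[
\binom{N/w}{t/2}\Big(\frac{wt}{2N}\Big)^t\le\Big(\frac{ewx}{2}\Big)^{t/2}\le x^{t/4}.
\]
Using eight partitions, the expected number of codewords in this range is at most $\sum_{t\ge1}(ew^{-3})^t\le1/4$.

Suppose next that $w^{-3}\le x\le\delta$. For $z\ge0$ we have $\ln\frac{1+e^{-2z}}{2}\le-\frac13\min\{z,1\}$. So by \eqref{eq:even}, the expected number of codewords of weight $t$ is at most
\[
(N+1)^w\exp\Big(N\Big[x\ln\frac ex-\frac{1-R}{6}\min\{xw,1\}\Big]\Big).
\]
If $x\le1/w$, the bracket is at most $x(1+3\ln w-(1-R)w/6)\le-w^{-3}$. Otherwise it is at most $-(1-R)/12$. Hence, for large $N$, the code has relative distance at least $\delta$ with probability at least $1/2$.

\emph{Erasures.} Put $\rho_1=1-R-2\eta$ and $\tau=(R'-R)/4$. Fix a set $E$ of size $\lfloor\rho_1N\rfloor$, so that $2^{|E|-m}\le2^{1-\eta N}$. We count codewords supported in $E$ with $x\ge\delta$.

If $|x-\rho_1/2|\le\tau$, then $|1-2x|\le R+2\eta+2\tau\le R+3\tau<R'$. Since $(R')^w\le\eta$ and $w$ is large, we get $|1-2x|^w\le\eta/4$. By \eqref{eq:even}, the expected number of such codewords is at most $(N+1)^w2^{1-\eta N}e^{\eta N/4}$.

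By Hoeffding's inequality, at most $2^{|E|+1}e^{-\tau^2N}$ words supported in $E$ have $|x-\rho_1/2|>\tau$. As $\delta\le x\le1-R$, they satisfy $|1-2x|^w\le\max\{1-2\delta,|1-2R|\}^w\le\tau^2$. They contribute at most $(N+1)^w2^{2-\eta N}$.

For large $N$ the total is at most $2^{-\eta N/2}$. The same bound then holds for every smaller set $E$. A $(\rho_1-\eta)$-random set has size above $\rho_1N$ with probability at most $e^{-2\eta^2N}$. By Markov's inequality, some $H$ has relative distance at least $\delta$ and
\[
\fail_{\ker H}(\rho_1-\eta)\le e^{-2\eta^2N}+4\cdot2^{-\eta N/2}\le2^{-\eta^2N}.\qedhere
\]
\end{proof}

\section{Decoding up to capacity}

We keep the notation of Section~\ref{sec:global}. A quantity is \emph{constant} if it does not depend on $n_0$.

\begin{theorem}\label{thm:decode}
In the setting of Theorem~\ref{thm:global}, assume that $r\ge1/\eta$. A deterministic algorithm finds all codewords within distance $\rho-2\eta$ of a given word $g$. Its running time is a constant times $n^{O(1)}$, where the exponent is absolute.
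\end{theorem}

\subsection{Weighted expanders have few large singular values}

Put $\gamma=(\beta\eta^3/72)^{1/2}$. By Lemma~\ref{lem:graph} and \eqref{eq:params}, the graph $G$ has expansion $\gamma^2/2$. The next lemma is a variant of the threshold-rank argument of~\cite{BRS11}.

\begin{lemma}\label{lem:rank}
Give each edge of $G$ a weight $\omega(e)\in[-1,1]$. The operator $(Pf)(u)=\E_{e\sim u}\omega(e)f(v(e))$ has at most $2/\gamma^2$ singular values that are at least $\gamma$.
\end{lemma}

\begin{proof}
Suppose there are $p\ge1$ such values. Collect the corresponding orthonormal singular functions into maps $\phi:U\to\mathbb{R}^p$ and $\psi:V\to\mathbb{R}^p$. Then $\E\phi\phi^{\mathsf T}=\E\psi\psi^{\mathsf T}=I$. For a random edge $(u,v)$ we have $\gamma p\le\E|\ip{\phi(u)}{\psi(v)}|$.

Define matrix-valued functions $\Phi=\phi\phi^{\mathsf T}/|\phi|$ and $\Psi=\psi\psi^{\mathsf T}/|\psi|$, with value zero where the denominator vanishes. In the Frobenius norm, $\|\Phi\|^2=\|\Psi\|^2=p$. By Cauchy--Schwarz,
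\[
\gamma^2p^2\le\E\big[|\phi(u)||\psi(v)|\big]\cdot\E\ip{\Phi(u)}{\Psi(v)}\le p\cdot\E\ip{\Phi(u)}{\Psi(v)}.
\]
For any matrix $Q$ of Frobenius norm one, $\ip{Q}{\E\Phi}\le\E|Q\phi|\le(\E|Q\phi|^2)^{1/2}=1$. So $\E\Phi$ has Frobenius norm at most one, and so does $\E\Psi$. Now \eqref{eq:mixing} gives $\gamma^2p\le1+\gamma^2p/2$.
\end{proof}

\subsection{Decoding one layer}

\begin{lemma}\label{lem:layer}
There is a polynomial-time procedure that takes a word $g$, a node $t$ and vectors $\hat\sigma_u\in\F_2^m$ for $u\in U$, and returns a constant number of layers. For every $x\in\cC$ with $\Delta(g,x)\le\rho-2\eta$, some returned layer $\hat x$ satisfies
\[
\big|\{u:\ \hat\sigma_u=\sigma^t_u(x)\text{ and }\hat x_u\ne x^t_u\}\big|\le\beta n_0.
\]
\end{lemma}

\begin{proof}
\emph{The procedure.} For each $u$, list all $y$ with $Hy=\hat\sigma_u$ that differ from $g^t_u$ on at most a $\rho-\eta$ fraction of the edges at $u$. They lie in a coset of the inner code, so there are at most $1/\eta$ of them by Lemma~\ref{lem:cz}. Call them $y_{u,1},y_{u,2},\dots$.

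For each $\ell\le1/\eta$, define edge weights as follows. An edge $e$ at $u$ has weight $0$ if $y_{u,\ell}$ exists and agrees with $g^t$ on $e$, and weight $1$ otherwise. Let $P_\ell$ be the resulting operator from Lemma~\ref{lem:rank}. By approximating its singular value decomposition, compute an operator of rank at most $2/\gamma^2$ that is within $2\gamma$ of $P_\ell$ in operator norm. Let $\mathcal N_\ell$ be a $\gamma$-net, of constant size, for the unit ball of its image.

For every choice of functions $f_\ell\in\mathcal N_\ell$, return the layer $\hat x_u=y_{u,\ell(u)}$, where $\ell(u)$ minimizes $f_\ell(u)$. If that list entry does not exist, put $\hat x_u=0$.

\emph{Correctness.} Let $a:V\to\{0,1\}$ indicate the symbols on which $x$ and $g$ agree, so that $\E a\ge1-\rho+2\eta$. Call $u$ \emph{good} if $\E_{e\sim u}a(v(e))\ge1-\rho+\eta$. By expansion and Chebyshev's inequality, at most a $2/(D\eta^2)\le\beta/2$ fraction of the vertices are not good.

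Suppose $u$ is good and $\hat\sigma_u=\sigma^t_u(x)$. Then $x^t_u=y_{u,\ell^*}$ for some $\ell^*$, and $(P_{\ell^*}a)(u)=0$. Any other list entry differs from $x^t_u$ on at least a $\rho$ fraction of the edges at $u$. So it differs from $g^t_u$ on at least an $\eta$ fraction of edges that also have $a(v(e))=1$. Thus $(P_\ell a)(u)\ge\eta$ for every $\ell\ne\ell^*$. This also holds when $y_{u,\ell}$ does not exist.

Since $\|a\|\le1$ and $\|P_\ell a\|\le1$, there are $f_\ell\in\mathcal N_\ell$ with $\|f_\ell-P_\ell a\|\le3\gamma$. The fraction of $u$ for which some $\ell$ has $|f_\ell(u)-(P_\ell a)(u)|\ge\eta/2$ is at most $36\gamma^2/\eta^3=\beta/2$. At every other good vertex with the correct syndrome, $\ell(u)=\ell^*$.
\end{proof}

\subsection{The final algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:decode}]
The algorithm has three steps.
\begin{enumerate}
\item Visit the nodes from the leaves to the root. At node $t$, compute $\hat\sigma_u$ by applying $\sigma^t_u$ to the layers already chosen for its children. Run Lemma~\ref{lem:layer}, and branch over all returned layers $\hat x^t$.
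\item On each branch, visit the nodes from the root to the leaves. At node $t$ we have a value for $Bx^t$. It is zero at the root, and elsewhere it is read, by (P2), from the vectors $Hx_u$ of the corrected parent layer. Subtract it from $B\hat x^t$, and use Fact~\ref{fact:ss} in each bit position to correct $\hat x^t$. Abandon the branch if this fails.
\item Output the resulting words that lie in $\cC$ and are within distance $\rho-2\eta$ of $g$.
\end{enumerate}
The tree has $M$ nodes, so the number of branches is constant. This gives the running time.

Fix $x\in\cC$ with $\Delta(g,x)\le\rho-2\eta$. Follow the branch that always takes the layer promised for $x$ by Lemma~\ref{lem:layer}. Let $p_t$ be the number of $u$ with $\hat x^t_u\ne x^t_u$. Then $p_t\le\beta n_0$ at the leaves, and $p_t\le\beta n_0+Kw_0(p_{t'}+p_{t''})$ elsewhere by (P1). As in the proof of Theorem~\ref{thm:global}, we get $p_t\le\Lambda^h\beta n_0=\delta_0n_0$ for every $t$. So Step~2 recovers the root layer of $x$ exactly, then the layers of its children, and so on. Hence $x$ is output.
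\end{proof}

\begin{corollary}\label{cor:algo}
The codes of Corollary~\ref{cor:main} satisfy item~4 of Theorem~\ref{thm:intro}.
\end{corollary}

\begin{proof}
We have $\eta=\eps/5$, $r\ge1/\eta$ and $\rho=1-R-3\eta$. So Theorem~\ref{thm:decode} decodes from radius $\rho-2\eta=1-R-\eps$. The code is an $(r,\rho-\eta)$-design, so by Lemma~\ref{lem:cz} the list has size at most $1/\eta=5/\eps$.
\end{proof}

\end{document}
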